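\documentclass[11pt]{article}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{result}[Theorem]{Main results}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}

\title{Quartic Double Fivefolds and Stable Rationality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study double covers of projective spaces branched along quartics, by specializing them to conic bundles whose discriminant contains a prescribed cubic hypersurface. We construct an invariant of zero-cycles on these special double covers, with values in the Chow group of the cubic modulo the class of a point. We deduce that a very general complex quartic double fivefold has no decomposition of the diagonal, and so is not stably rational. The same holds for a very general quartic double fivefold singular along a line.

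\medskip\noindent
\emph{2020 Mathematics Subject Classification:} 14E08; 14C25; 14J45; 14M20
\end{abstract}

\section{Introduction}\label{sec:intro}

Ever since Artin and Mumford found among them a unirational threefold which is not stably rational~\cite{AM}, double covers of projective spaces branched along quartics have served as a testing ground for the rationality problem. We call such a cover of $\bP^n$ a \emph{quartic double $n$-fold}; the smooth ones are the del Pezzo manifolds of degree two. Voisin introduced the specialization method in order to show that a very general quartic double solid is not stably rational~\cite{Voi15}. The same statement in dimensions four and five was announced in~\cite{Bea}, but the argument contained a gap (see the introduction of~\cite{HPT}). The case of dimension four was then settled by Hassett, Pirutka and Tschinkel~\cite{HPT}. For hypersurfaces in projective space much more is now known. After \cite{CTP,Tot,Sch,NO,PS,LS,Ott}, stable irrationality of the very general member has been proved in every dimension, for degree at least five by Hotchkiss~\cite{Hot} and for degree four by B\"ohning, Graf von Bothmer, Pirutka and Zhang~\cite{BBPZ}. These results do not cover quartic double spaces, whose Fano index $n-1$ is that of a cubic, and the case of dimension five has remained open.

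In this paper, we will settle this case. The quartic double fivefold is of particular interest as a Fano manifold of Calabi--Yau Hodge type~\cite{IM}. Its degenerations singular along a line were studied in connection with Kuznetsov's rationality conjecture in~\cite{CPZ}. The irrationality of its smooth members has recently been obtained through quantum cohomology by Brockhof, Galindo, Katzarkov and Muniz Martins (see the account in~\cite{Atoms}), which leaves open the question of stable rationality.

We work over $\bC$, and obtain the following.

\begin{result}[Theorems~\ref{thm:comparison} and~\ref{thm:fivefold}]\quad
\begin{enumerate}\itemsep=0pt
\item[$(1)$] A very general quartic double fivefold has no decomposition of the diagonal. It is neither stably rational nor retract rational, and each of its unirational parametrizations has even degree.
\item[$(2)$] The same holds for a very general quartic double fivefold singular along a line.
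\item[$(3)$] Let $n\ge 4$. If a very general quartic double $n$-fold has a decomposition of the diagonal, then so does every smooth cubic hypersurface of dimension $n-2$.
\end{enumerate}
\end{result}

Statements (1) and (2) follow from a slightly stronger form of (3), together with the theorem of Engel, de Gaay Fortman and Schreieder that a very general cubic threefold has no decomposition of the diagonal~\cite{EGFS}. For the proof of (3) we start from a smooth cubic $F=\{c=0\}$ and a line on it. These determine a linear form $\ell_0$ and a quadratic form $q$, and we consider the quartic double space
\begin{gather*}
X_t\colon\ y^2=u\,c+t^2(u-\ell_0)^2q .
\end{gather*}
Over a field of Laurent series, we attach to a point of $X_t$ the reduction of its projection to the ambient space of $F$, weighted by the order of contact with $F$. This assignment turns out to respect rational equivalence, and for small $t$ it attains the generic point of $F$.

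Several ingredients come from earlier work. The variety $X_t$ is a higher-dimensional analogue of the conic bundle of~\cite{AM} (Remark~\ref{rem:AM}). Proving non-triviality of an obstruction by means of a parameter along which a quadric bundle acquires a section is an idea of Schreieder~\cite{Sch}. Raising the dimension of a known example by degeneration goes back to Nicaise and Ottem~\cite{NO} and was continued in~\cite{Moe}. Our invariant is close in spirit to the cycle-theoretic versions of this method due to Pavic, Lange and Schreieder~\cite{PS,LS}, although it needs no semistable model or resolution of~$X_t$.

The sections are arranged in the following way. Section~\ref{sec:prelim} collects what we need on decompositions of the diagonal, tame symbols, and zero-cycles on cubic hypersurfaces. In Section~\ref{sec:reciprocity} we prove a reciprocity law for curves in the ambient space of a cubic (Proposition~\ref{prop:reciprocity}). In Section~\ref{sec:special} we introduce the varieties $X_t$, construct the invariant (Proposition~\ref{prop:invariant}) and evaluate it at two points (Proposition~\ref{prop:points}). In Section~\ref{sec:irrational} we deduce the Main results, and determine which very general double covers of $\bP^5$ are stably rational (Corollary~\ref{cor:double}).

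\section{Preliminaries}\label{sec:prelim}

All fields contain $\bC$, and Chow groups are those of~\cite{Ful}.

\subsection{Decomposition of the diagonal}

\begin{Definition}
Let $X$ be a geometrically integral projective variety of dimension $n$ over a field $k$, possibly singular, and let $e$ be a positive integer. An \emph{$e$-decomposition} of $X$ is an equality
\begin{gather}\label{eq:decomp}
e[\Delta_X]=[X]\times\zeta+Z\quad\text{in }\CH_n(X\times X),
\end{gather}
where $\zeta$ is a zero-cycle on $X$ and $Z$ is supported on $D\times X$ for a closed subset $D\subsetneq X$. A \emph{decomposition of the diagonal} is a $1$-decomposition.
\end{Definition}

Let $\delta_X\in X(k(X))$ be the generic point. By the localization sequence, $X$ has an $e$-decomposition if and only if
\begin{gather}\label{eq:generic}
e[\delta_X]=\zeta_{k(X)}\quad\text{in }\CH_0\big(X_{k(X)}\big)
\end{gather}
for some zero-cycle $\zeta$ on $X$. The next three statements are standard. We recall the arguments, since we use them for singular varieties and for arbitrary~$e$.

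\begin{Proposition}\label{prop:rational}
Let $X$ be a complex projective variety of dimension $n$.
\begin{enumerate}\itemsep=0pt
\item[$(1)$] If $X$ is retract rational, for example stably rational, then it has a decomposition of the diagonal.
\item[$(2)$] If there is a dominant rational map $\bP^n\dashrightarrow X$ of degree $e$, then $X$ has an $e$-decomposition.
\end{enumerate}
\end{Proposition}

\begin{proof}
In both cases there is a generically finite surjective morphism $f\colon Y\to X$, of degree $1$ or $e$ respectively, with $Y$ smooth, projective and retract rational. Such a $Y$ has a decomposition of the diagonal \cite[Section~1]{CTP}, and we push it forward by $f\times f$.
\end{proof}

\begin{Proposition}[{cf.\ \cite[Theorem~2.1]{Voi15} and \cite[Section~2]{CTP}}]\label{prop:special}
Let $\cX\to B$ be a flat projective morphism with geometrically integral fibers over a smooth complex variety $B$.
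\begin{enumerate}\itemsep=0pt
\item[$(1)$] A very general fiber has an $e$-decomposition if and only if the geometric generic fiber has one.
\item[$(2)$] In that case, the fiber over every closed point has an $e$-decomposition.
\end{enumerate}
\end{Proposition}

\begin{proof}
Outside a countable union of proper closed subsets of $B$, the fibers are isomorphic to the geometric generic fiber, compatibly with an isomorphism of the ground fields \cite[Lemma~2.1]{Via}. This gives~(1). For (2), we join the given point $b$ to a very general point by a curve, and so we may assume that $B$ is a smooth curve. After replacing $B$ by a finite cover, \eqref{eq:decomp} holds on the generic fiber. We apply the specialization homomorphism \cite[Section~20.3]{Ful} at a point over~$b$. It preserves the shape of~\eqref{eq:decomp}, because the closure of $D$ meets the special fiber in dimension less than~$n$.
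\end{proof}

\begin{Lemma}\label{lem:smoothpoints}
Suppose that $X$ has an $e$-decomposition over $k$, and let $L\supset k$ be a field. Then $e[P_0]=e[P_1]$ in $\CH_0(X_L)$ for any two smooth points $P_0,P_1\in X(L)$.
\end{Lemma}

\begin{proof}
The equality \eqref{eq:generic} remains true over $L(X)$. A regular system of parameters at $P_i$ gives a chain of discrete valuation rings leading from $L(X)$ to $L$, the residue field of each being the fraction field of the next. The composite of the corresponding specialization homomorphisms sends $[\delta_X]$ to $[P_i]$ and $\zeta_{L(X)}$ to $\zeta_L$. Hence $e[P_i]=\zeta_L$ for $i=0,1$.
\end{proof}

The following theorem is the only deep result which we use in the proof of the Main results. It rests on a criterion of Voisin~\cite{Voi17}.

\begin{Theorem}[\cite{EGFS}]\label{thm:EGFS}
A very general cubic threefold in $\bP^4_\bC$ has no decomposition of the diagonal.
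\end{Theorem}

\subsection{Tame symbols}

Let $w\colon E^*\to\bZ$ be a normalized discrete valuation of a field $E$. The \emph{tame symbol} of $a,b\in E^*$ is the element
\begin{gather*}
\partial_w(a,b)=(-1)^{w(a)w(b)}\,\overline{a^{w(b)}b^{-w(a)}}
\end{gather*}
of the multiplicative group of the residue field. It is multiplicative in each argument. If $w=\ord_C$ for a prime divisor $C$ on a normal scheme, we write $\partial_C$ for $\partial_w$. For a closed point $x$ of a one-dimensional integral scheme $C$, we denote by $\ord_{C,x}$ the order function defined by lengths \cite[Section~1.2 and Appendix~A.3]{Ful}.

\begin{Theorem}[{\cite[Proposition~1]{Kat}, see also \cite{Stacks}}]\label{thm:kato}
Let $\cC$ be a normal integral excellent scheme of dimension two, and $x\in\cC$ a point of codimension two. For any non-zero rational functions $a$, $b$ on $\cC$, we have
\begin{gather*}
\sum_{C\ni x}\ord_{C,x}\big(\partial_C(a,b)\big)=0,
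\end{gather*}
where $C$ runs over the prime divisors through $x$.
\end{Theorem}

\subsection{Cubic hypersurfaces with a line}\label{subsec:cubic}

The notation introduced here is kept for the rest of the paper. Let $m\ge3$, and let $F=\{c=0\}\subset\bP^m_\bC$ be a smooth cubic hypersurface. It contains a line $\Lambda$, and we choose coordinates $z=(z_0,\dots,z_m)$ such that $\Lambda=\{z_2=\dots=z_m=0\}$. Then
\begin{gather*}
c\equiv\ell_0z_0^2+2\ell_1z_0z_1+\ell_2z_1^2 \mod (z_2,\dots,z_m)^2,
\end{gather*}
where $\ell_0$, $\ell_1$, $\ell_2$ are linear forms in $z_2,\dots,z_m$. The tangent hyperplane of $F$ at the point $(a:b:0:\dots:0)\in\Lambda$ is
\begin{gather}\label{eq:tangent}
\ell_0a^2+2\ell_1ab+\ell_2b^2=0 .
\end{gather}
In particular $\ell_0\neq0$, since it defines the tangent hyperplane at $o=(1:0:\dots:0)$. We put
\begin{gather*}
q=\ell_1^2-\ell_0\ell_2 .
\end{gather*}

\begin{Definition}
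A point $x\in F(\kappa)$ over a field $\kappa$ is \emph{split} if $q(x)$ is a square in $\kappa$, possibly zero.
\end{Definition}

This does not depend on the choice of homogeneous coordinates for $x$. Note that
\begin{gather}\label{eq:nonsplit}
q(x)\neq0\quad\text{and}\quad\ell_0(x)\ne0\qquad\text{if $x$ is not split.}
\end{gather}
For a finite extension $\kappa'/\kappa$ and $x\in F(\kappa')$, we write $[x]\in\CH_0(F_\kappa)$ for the push-forward of $[\Spec\kappa']$. Our invariant will take its values in the group
\begin{gather*}
A(\kappa)=\CH_0(F_\kappa)/\bZ[o].
\end{gather*}
By \eqref{eq:generic}, the cubic $F$ has a decomposition of the diagonal if $[\delta_F]=0$ in $A(\bC(F))$. The following lemma expresses the classical unirational parametrization of degree two \cite[Appendix~B]{CG} in terms of zero-cycles.

\begin{Lemma}\label{lem:cubic}
Let $\kappa$ be a field and $\kappa'/\kappa$ a finite extension.
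\begin{enumerate}\itemsep=0pt
\item[$(1)$] For every $\gamma\in\CH_1(\bP^m_\kappa)$, the intersection class $F\cdot\gamma\in\CH_0(F_\kappa)$ vanishes in $A(\kappa)$.
\item[$(2)$] If $x\in F(\kappa')$ is split, then $[x]=0$ in $A(\kappa)$.
\item[$(3)$] The group $A(\kappa)$ is annihilated by $2$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The group $\CH_1(\bP^m_\kappa)$ is generated by $[\Lambda]$, and $F\cdot[\Lambda]=c_1(\cO(3))\cap[\Lambda]=3[o]$. This shows~(1).

For (2), we may assume $\kappa'=\kappa$ by pushing forward. The binary form in $(a,b)$ obtained by evaluating \eqref{eq:tangent} at $x$ has square discriminant, so it has a non-trivial zero over $\kappa$. Thus $x$ lies in the tangent hyperplane at some $p\in\Lambda(\kappa)$, and $[p]=[o]$. If $x=p$, there is nothing more to prove. Otherwise let $M$ be the line through $x$ and $p$. If $M\subset F$, then $[x]=[p]$. If $M\not\subset F$, then $[x]+2[p]=F\cdot[M]=3[o]$. In each case $[x]=[o]$.

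Finally, any point of $F$ becomes split over an extension of degree at most two, so (3) follows from~(2).
\end{proof}

\section{A reciprocity law}\label{sec:reciprocity}

In this section, we obtain a relation in $A(\kappa)$ from a rational function on a curve over $\kappa((s))$ which maps to $\bP^m$. No double cover is involved yet.

We begin with some notation. Let $\kappa$ be a field, $R=\kappa[[s]]$ and $L=\kappa((s))$. A finite extension $L'$ of $L$ is complete for a unique normalized discrete valuation $v'$ lying over that of $L$. If $\kappa'$ is its residue field, then
\begin{gather}\label{eq:ef}
[L':L]=v'(s)\,[\kappa':\kappa].
\end{gather}
Homogeneous coordinates of a point $x\in\bP^m(L')$ are called \emph{normalized} if their minimal valuation is zero, and they define the reduction $\bar x\in\bP^m(\kappa')$. We set
\begin{gather*}
\langle\bar x\rangle=
\begin{cases}
[\bar x]\in A(\kappa)&\text{if }\bar x\in F(\kappa'),\\
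0&\text{otherwise}.
\end{cases}
\end{gather*}

Let $\Gamma$ be a normal integral projective curve over $L$, let $z\colon\Gamma\to\bP^m_L$ be a morphism whose image is not contained in $F_L$, and let $\varphi\in L(\Gamma)^*$. For a closed point $P\in\Gamma$, we denote by $v_P$ the normalized valuation of $L(P)$, by $\kappa_P$ its residue field, and by $\bar z_P\in\bP^m(\kappa_P)$ the reduction of $z(P)$. We choose an index $i$ with $z_i(\bar z_P)\ne0$, regard $c/z_i^3$ as an element of $L(\Gamma)^*$, and define
\begin{gather}\label{eq:nP}
n_P(\varphi)=v_P\big(\partial_P\big(c/z_i^3,\varphi\big)\big)\in\bZ .
\end{gather}
If $j$ is another such index, then $z_i/z_j$ is a unit at $P$ whose value is a unit for $v_P$. Hence $n_P(\varphi)$ does not depend on $i$. It vanishes for all but finitely many $P$.

\begin{Proposition}\label{prop:reciprocity}
In the above situation,
\begin{gather*}
\sum_{P\in\Gamma}n_P(\varphi)\,\langle\bar z_P\rangle=0\quad\text{in }A(\kappa).
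\end{gather*}
\end{Proposition}

\begin{proof}
We embed $\Gamma$ in some $\bP^r_L$, and let $\cC$ be the normalization of the closure of the graph of $z$ in $\bP^r_R\times_R\bP^m_R$. Since $R$ is excellent, $\cC$ is a normal integral scheme of dimension two, flat and projective over $R$, with generic fiber $\Gamma$. The morphism $z$ extends to $z\colon\cC\to\bP^m_R$. The closed points of $\cC$ lie in the special fiber and have codimension two.

Let $S$ be the set of closed points $x\in\cC$ with $z(x)\in F_\kappa$. For each $x\in S$ we choose $i$ with $z_i(x)\ne0$ and put $c_x=c/z_i^3$. Theorem~\ref{thm:kato} gives
\begin{gather}\label{eq:double}
\sum_C\ \sum_{x\in S\cap C}\ord_{C,x}\big(\partial_C(c_x,\varphi)\big)\,z_*[x]=0
\end{gather}
as a zero-cycle on $F_\kappa$, where $C$ runs over the prime divisors of $\cC$. The sum is finite, since the $c_x$ are taken from a finite set of functions. We compute the inner sum for each $C$.

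Suppose first that $C$ is the closure of a closed point $P\in\Gamma$. Then $C$ is finite over the complete ring $R$. So it is the spectrum of a local domain, whose normalization is the valuation ring of $v_P$. Its closed point $x$ belongs to $S$ if and only if $\bar z_P\in F$. In that case we have
\begin{gather*}
\ord_{C,x}=[\kappa_P:\kappa(x)]\,v_P\qquad\text{and}\qquad[\kappa_P:\kappa(x)]\,z_*[x]=[\bar z_P],
\end{gather*}
the first equality by \cite[Appendix~A.3]{Ful}. Hence the inner sum has class $n_P(\varphi)\langle\bar z_P\rangle$. If $\bar z_P\notin F$, both are zero.

Suppose next that $C$ is a component of the special fiber, and put $a=\ord_C(\varphi)$. For each $i$ such that $z_i$ does not vanish identically on $C$, let $b_i=\partial_C\big(c/z_i^3,\varphi\big)$. Then $b_i/b_j=(z_j/z_i)^{3a}$, so that $\sigma=b_iz_i^{3a}$ is a well-defined rational section of $z^*\cO(3a)|_C$. The inner sum is the push-forward of the part of the divisor of $\sigma$ which is supported on $S$. If $z(C)\subset F_\kappa$, this part is the whole divisor, and its push-forward has class
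\begin{gather*}
c_1(\cO(3a))\cap z_*[C]=a\,(F\cdot z_*[C])\quad\text{in }\CH_0(F_\kappa).
\end{gather*}
If $z(C)\not\subset F_\kappa$, then $\ord_C\big(c/z_i^3\big)=0$ and $\sigma=(z^*c)^a|_C$. By the projection formula \cite[Proposition~2.3]{Ful}, the class is again $a\,(F\cdot z_*[C])$. In both cases it vanishes in $A(\kappa)$ by Lemma~\ref{lem:cubic}(1). Therefore \eqref{eq:double} reduces to the required relation.
\end{proof}

\section{Special quartic double spaces}\label{sec:special}

In this section, we associate with the pair $(F,\Lambda)$ a one-parameter family of singular quartic double spaces of dimension $m+1=\dim F+2$, and study their zero-cycles.

\subsection{The equation}

Let $(z_0,\dots,z_m,u,y)$ be coordinates on the weighted projective space $\bP\big(1^{m+2},2\big)$, where $y$ has weight two.

\begin{Definition}\label{dfn:X}
For an element $t$ of a field $k$, we denote by $X_t$ the quartic double $(m+1)$-fold over $k$ given by $y^2=g_t$, where
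\begin{gather*}
g_t=u\,c(z)+t^2\big(u-\ell_0(z)\big)^2q(z).
\end{gather*}
\end{Definition}

The restriction of $g_t$ to the hyperplane $u=\ell_0$ is $\ell_0c$. It is not a square, because $\ell_0\ne0$ and $c$ is an absolutely irreducible cubic form. Hence $X_t$ is geometrically integral for every $t$. The projection $X_t\dashrightarrow\bP^m$ to the coordinates $z$ is defined outside the single point $z=y=0$.

\begin{Remark}\label{rem:AM}
This projection makes $X_t$ birational to a conic bundle over $\bP^m$. The discriminant of $g_t$ with respect to $u$ is
\begin{gather*}
c\,\big(c-4t^2\ell_0q\big).
\end{gather*}
Thus the conic bundle degenerates along two cubics which agree on the quadric $\{q=0\}$, as the example of~\cite{AM} does over $\bP^2$. The obstruction there comes from a double cover of a plane cubic. Here it will come from the group $A(\kappa)$.
\end{Remark}

\subsection{An invariant of zero-cycles}

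Let $\kappa$ be a field, $L=\kappa((s))$ and $t\in L^*$. We regard $X_t$ as a variety over $L$.

\begin{Definition}
Let $L'$ be a finite extension of $L$ with normalized valuation $v'$, and let $P=(z:u:y)\in X_t(L')$. If $c(z)=0$, which includes the case $z=0$, we put $I(P)=0$. Otherwise we scale the coordinates so that $z$ is normalized, and put
\begin{gather*}
I(P)=v'(c(z))\,\langle\bar z\rangle\in A(\kappa).
\end{gather*}
Applying this to each closed point over its residue field, and extending linearly, we obtain a homomorphism $I$ from the group of zero-cycles on $X_t$ to $A(\kappa)$.
\end{Definition}

If $P$ is viewed over a finite extension $L''$ of $L'$, then the valuation is multiplied by the ramification index and $\langle\bar z\rangle$ by the residue degree. So \eqref{eq:ef} gives
\begin{gather}\label{eq:extension}
I(P_{L''})=[L'':L']\,I(P).
\end{gather}

\begin{Proposition}\label{prop:invariant}
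The map $I$ vanishes on cycles rationally equivalent to zero. It therefore induces a homomorphism $I\colon\CH_0(X_t)\to A(\kappa)$.
\end{Proposition}

The proof depends on writing the equation of $X_t$ as a norm equation,
\begin{gather}\label{eq:norm}
y^2-q\cdot\big(t(u-\ell_0)\big)^2=u\,c ,
\end{gather}
and we first record the elementary property of norms that is needed.

\begin{Lemma}\label{lem:norm}
Let $\nu$ be a valuation of a field $E$, with values in any ordered abelian group. Let $d\in E$ be a unit for $\nu$ whose residue is not a square. Then
\begin{gather*}
\nu\big(a^2-db^2\big)=2\min\{\nu(a),\nu(b)\}\quad\text{for all }a,b\in E.
\end{gather*}
\end{Lemma}

\begin{proof}
If $a=b=0$, both sides are infinite. Otherwise we may scale $a$ and $b$ so that the minimum is zero. Then $\bar a^2-\bar d\,\bar b^2\neq0$, since $\bar d$ is not a square.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:invariant}]
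Let $f\colon\Gamma\to X_t$ be the normalization of an integral closed curve, and let $\varphi\in L(\Gamma)^*$. For a closed point $P\in\Gamma$, we view $f(P)$ as an $L(P)$-point of $X_t$. By \eqref{eq:extension}, we have to show that
\begin{gather*}
\sum_{P\in\Gamma}\ord_P(\varphi)\,I(f(P))=0 .
\end{gather*}
If $c$ vanishes identically on $f(\Gamma)$, every term is zero by definition. Otherwise the projection extends to a morphism $z\colon\Gamma\to\bP^m_L$ whose image is not contained in $F_L$. By Proposition~\ref{prop:reciprocity}, it then suffices to prove that
\begin{gather}\label{eq:local}
\ord_P(\varphi)\,I(f(P))=n_P(\varphi)\,\langle\bar z_P\rangle
\end{gather}
for every closed point $P$.

Both sides of \eqref{eq:local} are integer multiples of $\langle\bar z_P\rangle$. By Lemma~\ref{lem:cubic}(2), we may therefore assume that $\bar z_P$ lies on $F$ and is not split over $\kappa_P$. We choose $i$ with $z_i(\bar z_P)\ne0$ and work in the chart $z_i=1$. Then $z_j$, $u$, $y$, $c$, $q$ and $\ell_0$ become elements of $L(\Gamma)$ satisfying~\eqref{eq:norm}. The functions $z_j$ are regular at $P$, and their values at $P$ are integral for $v_P$. By~\eqref{eq:nonsplit}, the values $q(P)$ and $\ell_0(P)$ are units for $v_P$. Moreover $q(P)$ is not a square in $L(P)$, since its residue is not a square in $\kappa_P$.

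Write $w=\ord_P$. We have $w(t)=0$ because $t\in L^*$, so Lemma~\ref{lem:norm} and \eqref{eq:norm} give
\begin{gather}\label{eq:orders}
w(u)+w(c)=2\min\{w(y),w(u-\ell_0)\}.
\end{gather}
If $w(u)<0$, the right-hand side is at most $2w(u)$ and the left-hand side is at least $w(u)$, which is impossible. Hence $u$ is regular at $P$, and so is $y$ by \eqref{eq:norm}. It follows that $f(P)=(z(P):u(P):y(P))$. Two cases remain.

\emph{The case $w(c)=0$.} Here $\partial_P(c,\varphi)=c(P)^{w(\varphi)}$. Thus $n_P(\varphi)=w(\varphi)\,v_P(c(P))$, which gives~\eqref{eq:local}.

\emph{The case $w(c)>0$.} Here $I(f(P))=0$, so by Lemma~\ref{lem:cubic}(3) it is enough to show that $n_P(\varphi)$ is even. We choose a uniformizer $\pi$ at $P$ and define
\begin{gather*}
\nu(a)=\big(w(a),w'(a)\big),\qquad w'(a)=v_P\big(\big(a\pi^{-w(a)}\big)(P)\big)\qquad\text{for }a\in L(\Gamma)^*.
\end{gather*}
This is a valuation of $L(\Gamma)$ with values in the lexicographically ordered group $\bZ^2$, and its residue field is $\kappa_P$. By \eqref{eq:orders} we have $w(u-\ell_0)>0$. Hence $u(P)=\ell_0(P)$, and $\nu(u)=0$. Since $q$ is a unit for $\nu$ whose residue is not a square, Lemma~\ref{lem:norm} and \eqref{eq:norm} show that
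\begin{gather*}
\nu(c)=\nu(uc)\in2\bZ^2 .
\end{gather*}
On the other hand, the definition \eqref{eq:nP} reads
\begin{gather*}
n_P(\varphi)=w(\varphi)\,w'(c)-w(c)\,w'(\varphi).
\end{gather*}
Both $w(c)$ and $w'(c)$ are even, and therefore so is $n_P(\varphi)$.
\end{proof}

\subsection{Values of the invariant}

So far $t$ has been an arbitrary element of $L^*$. We now take it small, and take for $\kappa$ the function field of the cubic.

\begin{Proposition}\label{prop:points}
Let $\kappa=\bC(F)$, $L=\kappa((s))$ and $t=s^N$ with $N\ge2$. Then there are smooth points $P_0,P_1\in X_t(L)$ such that
\begin{gather*}
I(P_0)=0,\qquad I(P_1)=[\delta_F].
\end{gather*}
\end{Proposition}

\begin{proof}
Let $v$ be the valuation of $L$. Suppose that $z\in\kappa[[s]]^{m+1}$ is normalized and $v(c(z))\le1$, and put $u=c(z)$. Then
\begin{gather*}
g_t(z,u)=c(z)^2+s^{2N}\big(c(z)-\ell_0(z)\big)^2q(z)\in c(z)^2\big(1+s\kappa[[s]]\big),
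\end{gather*}
because $2N>2$. Hence $g_t(z,u)=y^2$ for some $y\in L^*$, and we obtain a point $P(z)=(z:u:y)\in X_t(L)$. It is a smooth point, since the double cover is \'etale where $y\ne0$.

For $P_0$ we take $P(z)$ with any $z\in\bC^{m+1}$ such that $c(z)\ne0$. Then $I(P_0)=0$. For $P_1$, let $\delta\in\kappa^{m+1}$ be homogeneous coordinates of $\delta_F$. As $F$ is smooth, $(\partial c/\partial z_j)(\delta)\ne0$ for some $j$. Let $z$ be obtained from $\delta$ by adding $s$ to its $j$-th coordinate. Then $\bar z=\delta_F$ and $v(c(z))=1$, so the point $P_1=P(z)$ satisfies $I(P_1)=[\delta_F]$.
\end{proof}

\section{Stable irrationality}\label{sec:irrational}

In this section, we pass from the varieties $X_t$ to very general quartic double spaces. We first work in arbitrary dimension, and then turn to dimension five.

\subsection{Comparison with cubic hypersurfaces}

\begin{Proposition}\label{prop:Xt}
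Suppose that $F$ has no decomposition of the diagonal. Then, for very general $t\in\bC$, the variety $X_t$ has no $e$-decomposition with $e$ odd.
\end{Proposition}

\begin{proof}
By Proposition~\ref{prop:special}(1), applied to the family over the affine $t$-line, it suffices to prove the same statement for $X_t$ over $\overline{\bC(t)}$, where $t$ is an indeterminate. Suppose that this variety has an $e$-decomposition with $e$ odd. The decomposition is defined over a finite extension of $\bC(t)$. By Puiseux's theorem, this extension embeds in $\bC((s))$ with $t=s^N$ for some $N$, and we may assume $N\ge2$.

Let $\kappa=\bC(F)$ and $L=\kappa((s))\supset\bC((s))$, and let $P_0$, $P_1$ be the points of Proposition~\ref{prop:points}. Lemma~\ref{lem:smoothpoints} gives $e[P_0]=e[P_1]$ in the Chow group of $X_t$ over $L$. Applying the homomorphism of Proposition~\ref{prop:invariant}, we obtain $e[\delta_F]=0$ in $A(\kappa)$. Since $e$ is odd, Lemma~\ref{lem:cubic}(3) gives $[\delta_F]=0$ in $A(\kappa)$. Then $F$ has a decomposition of the diagonal, contrary to the assumption.
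\end{proof}

\begin{Theorem}\label{thm:comparison}
Let $n\ge4$, and suppose that some smooth complex cubic hypersurface of dimension $n-2$ has no decomposition of the diagonal. Let $X$ be either a very general quartic double $n$-fold, or a very general quartic double $n$-fold singular along a line. Then $X$ has no $e$-decomposition with $e$ odd.
\end{Theorem}

\begin{proof}
We take this cubic as $F$, so that $m=n-1$ and $X_t$ has dimension $n$. In the first case, let $V$ be the space of all quartic forms in $z_0,\dots,z_m,u$. In the second case, we may fix the line by a projective transformation, and we let $V$ be the space of quartic forms in the ideal $(u,z_2,\dots,z_m)^2$. Since
\begin{gather*}
c\in(z_2,\dots,z_m)\qquad\text{and}\qquad q\in(z_2,\dots,z_m)^2,
\end{gather*}
we have $g_t\in V$ in both cases.

Let $B\subset V$ be the open subset of forms which are not squares. The double covers $y^2=g$ for $g\in B$ form a flat projective family with geometrically integral fibers, and this family contains $X_t$ for every $t\in\bC$. If its very general member had an $e$-decomposition with $e$ odd, then every $X_t$ would have one by Proposition~\ref{prop:special}(2). This contradicts Proposition~\ref{prop:Xt}.
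\end{proof}

\subsection{Quartic double fivefolds}

\begin{Theorem}\label{thm:fivefold}
Let $X$ be a very general complex quartic double fivefold, or a very general one singular along a line. Then $X$ has no $e$-decomposition with $e$ odd. In particular, $X$ is neither stably rational nor retract rational, and every dominant rational map $\bP^5\dashrightarrow X$ has even degree.
\end{Theorem}

\begin{proof}
By Theorem~\ref{thm:EGFS}, the hypothesis of Theorem~\ref{thm:comparison} holds for $n=5$. The remaining assertions follow from Proposition~\ref{prop:rational}.
\end{proof}

Okada proved that a cyclic cover of $\bP^n_\bC$, $n\geq 3$, branched along a very general hypersurface of degree at least $n+1$ is not stably rational~\cite{Oka}. For double covers of $\bP^5$, this left only the quartic case undecided. We thus obtain the following.

\begin{Corollary}\label{cor:double}
The double cover of $\bP^5_\bC$ branched along a very general hypersurface of degree $2d$ is stably rational if and only if $d=1$.
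\end{Corollary}

\begin{proof}
For $d=1$ the cover is a smooth quadric. The case $d=2$ is Theorem~\ref{thm:fivefold}, and the case $d\ge3$ is Okada's theorem.
\end{proof}

\begin{Remark}\quad
\begin{enumerate}\itemsep=0pt
\item[(1)] For $n=4$ the hypothesis of Theorem~\ref{thm:comparison} fails, since smooth cubic surfaces are rational. So the theorem does not recover the result of~\cite{HPT}, and its proof does not use that result.
\item[(2)] For $n\ge6$ we obtain only a conditional statement, because we know of no smooth complex cubic of dimension at least four without a decomposition of the diagonal. Very general cubics of these dimensions are expected to be stably irrational, see~\cite{BBPZ}.
\end{enumerate}
\end{Remark}

\end{document}
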